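\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\bC}{\mathbb{C}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bS}{\mathbb{S}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\sys}{\operatorname{sys}}\newcommand{\stsys}{\operatorname{stsys}}
\newcommand{\osc}{\operatorname{osc}}\newcommand{\uni}{\operatorname{uni}}
\newcommand{\la}{\langle}\newcommand{\rg}{\rangle}\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Two-systolic freedom in positive scalar curvature}
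\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the K\"ahler hypothesis cannot be removed from the recent $2$-systolic inequalities in positive scalar curvature, whatever the constant. The manifolds $\CP^2$ and $\bS^2\times\bS^2$, their connected sums, and all closed simply connected manifolds of dimension at least five that admit positive scalar curvature carry metrics with $R\ge1$ and arbitrarily large $2$-systole. We also show that the stable $2$-systole is unbounded on simply connected spin four-manifolds with $R\ge 1$ as the second Betti number grows. For K\"ahler metrics, we strengthen the sharp systolic inequality by producing a rational curve of the same area bound through every point.
\end{abstract}

\maketitle

\section{Introduction}

A closed three-manifold with scalar curvature $R\ge1$ and $\pi_2\neq0$ contains a non-contractible sphere of area at most $8\pi$ \cite{BBN}. A basic question is whether such a bound persists on higher-dimensional manifolds like $\CP^n$ and $\bS^2\times\bS^2$. It does for K\"ahler metrics. Extending work of Sha \cite{Sha} on surfaces, Tsiamis \cite[Theorem 1.1]{Tsi} proved that a compact K\"ahler $n$-fold with positive average scalar curvature $\bar R(\omega)$ satisfies the sharp inequality
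\begin{equation}\label{eq:tsi}
\max\{\sys_2(X,\omega),\sys_{\pi_2}(X,\omega)\}\le 4\pi n(n+1)\,\bar R(\omega)^{-1}.
\end{equation}
Our main theorem shows that the Riemannian version of \eqref{eq:tsi} fails for every constant, even under a pointwise curvature bound.

\begin{theorem}\label{thm:main}
Let $M$ be one of the following:
\begin{enumerate}[(a)]
\item a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and $\bS^2\times\bS^2$;
\item a closed simply connected manifold of dimension at least $5$ that admits a metric of positive scalar curvature.
\end{enumerate}
Then, for every $A>0$, there is a Riemannian metric $g$ on $M$ with
\[
R_g\ge1\qquad\text{and}\qquad \sys_2(M,g)\ge A .
\]
If $H_2(M;\bZ)$ is torsion-free, the same metric has $\sys_{\pi_2}(M,g)\ge A$.
\end{theorem}

In particular, both systoles are unbounded on $\CP^n$, on the quadric $Q^n$ and on $(\bS^2)^n$ for every $n\ge2$. Uniform bounds had been expected on $\CP^n$ and $(\bS^2)^n$; see \cite[\S1]{Str}, where the problems for $\bS^2\times\bS^2$ and $\CP^n$ are attributed to Questions 6.2 and 6.3 of a survey by Richard and Zhu. By the theorems of Lichnerowicz, Donaldson and Freedman, every closed simply connected four-manifold of positive scalar curvature is homeomorphic to $\bS^4$ or to a manifold in (a). Simple connectivity cannot be dropped from (b), since Zhu \cite{Zhu} proved a sharp bound on $\bS^2\times T^{d-2}$ for $d\le7$.

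The \textbf{stable $2$-systole} behaves differently. Stryker \cite{Str} bounded it on spin manifolds that are \textbf{$2$-essential}, meaning that a product of degree-two classes is non-zero in top degree. Cecchini--Hirsch--Zeidler \cite{CHZ} found the sharp bound on $\CP^n$. Tsiamis \cite[Theorems 1.2 and 1.3]{Tsi} extended it to $2$-essential spin$^c$ manifolds with $b_2=1$, and gave a bound depending on $b_2$ in general; see also Kumar \cite{Kum}. We show that this dependence is unavoidable.

\begin{theorem}\label{thm:stable}
For every $n\ge2$ and $A>0$, there is a closed, simply connected, $2$-essential spin manifold $(M^{2n},g)$ with $R_g\ge1$ and $\stsys_2(M,g)\ge A$.
\end{theorem}

Within the K\"ahler class of metrics, \eqref{eq:tsi} can be strengthened. Let $\uni(X,\omega)$ be the least number $A$ such that every point of $X$ lies on a rational curve of area at most $A$. This quantity dominates both systoles in \eqref{eq:tsi}.

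\begin{theorem}\label{thm:kahler}
Let $(X,\omega)$ be a compact K\"ahler $n$-fold with $\bar R(\omega)>0$, and let $r$ be the dimension of the general fiber of its maximal rationally connected (MRC) fibration. Then
\[
\uni(X,\omega)\cdot\bar R(\omega)\le4\pi n(r+1)\le4\pi n(n+1).
\]
The value $4\pi n(n+1)$ is attained if and only if $X\simeq\CP^n$.
\end{theorem}

Sha--Wang \cite{SW} proved $\sys_2\cdot\min R_\omega\le4\pi r(r+1)$ when $R_\omega>0$ pointwise. Their constant is better for $r<n$, whereas Theorem \ref{thm:kahler} only involves the total scalar curvature. See \cite{DGX,LSWZ} for recent analytic constructions of rational curves through a given point.

The earlier work closest to Theorem \ref{thm:main} is that of Richard \cite{Ric}, who bounded the $2$-systole of sufficiently stretched metrics on $\bS^2\times\bS^2$, and of Katz--Suciu \cite{KS}, who proved $2$-systolic freedom with volume in place of scalar curvature. As in the latter theory, we make attached handles so long that small cycles cannot use them. Our curvature tools are the surgery and bordism methods of Gromov--Lawson \cite{GL} and Stolz \cite{St92,St94}, and torus quotients with large weights, which are familiar from Wang--Ziller \cite{WZ}.

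We do not treat exotic four-manifolds or torsion classes in $\pi_2$. We also do not determine the growth rate in $b_2$ in Theorem \ref{thm:stable}.

\section{Outline of the paper}

\subsection{Notation and conventions}
Manifolds are smooth and oriented. We abbreviate positive scalar curvature to PSC, and call two PSC metrics \textbf{isotopic} if they are joined by a path of PSC metrics.

\begin{definition}
As in \cite{Tsi}, $\sys_2(M,g)$ is the infimal mass of an integral $2$-cycle that is non-zero in $H_2(M;\bZ)/\mathrm{tors}$, and $\sys_{\pi_2}(M,g)$ is the infimal area of a non-contractible map $\bS^2\to M$. The \textbf{stable norm} of $z\in H_2(M;\bZ)$ is $\|z\|_{\rm st}=\inf\{\mathbf M(T)/k:[T]=kz\}$, and $\stsys_2(M,g)$ is its infimum over non-torsion classes.
\end{definition}

A closed $2$-form $\omega$ whose \textbf{comass} (its supremum on orthonormal pairs) is at most $C$ satisfies $|\int_z\omega|\le C\|z\|_{\rm st}$. If $M$ is simply connected and $H_2(M;\bZ)$ is torsion-free, then $\sys_{\pi_2}\ge\sys_2$ by the Hurewicz theorem. This gives the last assertion of Theorem \ref{thm:main}.

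\begin{definition}
Let $X$ be a compact Riemannian manifold, $\Lambda$ a lattice, and $f\in H^2(X;\Lambda)$. We write $\sys_f(X)$ for the infimal mass of an integral $2$-cycle $T$ with $\la f,T\rg\ne0$. We call $X$ a \textbf{block} if $R>1$ and the metric is a product near $\partial X$. For $N$ closed, the pair $(N,f)$ is \textbf{$A$-large} if $N$ has a metric with $R>1$ and $\sys_f>A$.
\end{definition}

Theorem \ref{thm:main} says that $(M,f)$ is $A$-large for the tautological class $f$ with values in $H_2(M;\bZ)/\mathrm{tors}$. Largeness is preserved by composing $f$ with a homomorphism of lattices.

\subsection{Outline of the arguments}
A weighted projective plane with large weights has an orbifold metric with $R>1$ in which every homologically non-trivial cycle \emph{avoiding the singular points} has large area. Positive scalar curvature allows us to pull the singular points out into arbitrarily long necks, which no integral cycle of bounded area can cross. We prove these facts in Section \ref{sec:prelim}. In Section \ref{sec:four}, we close up the necks to obtain $\CP^2$ and $\bS^2\times\bS^2$.

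In Section \ref{sec:high}, we show that toric orbifolds with large weights approximate toric manifolds $p$-adically, and deduce that the relevant bordism classes all have large representatives. Section \ref{sec:stable} proves Theorem \ref{thm:stable} using circle bundles over three-manifolds modeled on graphs. Section \ref{sec:kahler} derives Theorem \ref{thm:kahler} from known results in birational geometry. The last two sections are independent of Sections \ref{sec:four} and \ref{sec:high}.

\section{Preliminaries from surgery theory}\label{sec:prelim}

We first record the construction of Gromov--Lawson \cite{GL}, with the control that we need.

\begin{lemma}\label{lem:bend}
Let $(N,g)$ be closed with $R_g>1$. Suppose that $N$ is a manifold and $S$ is a closed submanifold of codimension $q\ge3$, or that $N$ is an orbifold of dimension $q\ge3$ and $S$ is a finite set containing its singular points. For all small $\delta$, the complement $N^\circ$ of the open $\delta$-tube around $S$ has a block metric with the same boundary metric as $g$, and a $1$-Lipschitz map from this block to $(N^\circ,g)$ homotopic to the identity. Both are equivariant under isometries preserving $S$.
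\end{lemma}

\begin{proof}
Let $r$ be the distance to $S$. Consider the hypersurface of $N\times\bR$ swept out by a curve in the $(r,t)$-plane that starts along the $r$-axis and ends along the line $r=\delta$. The required map is the projection to $N$. If $\sigma(r)$ is the sine of the angle between the curve and the $r$-axis, the Gauss equation gives
\[
\hat R=R_g-2\sigma^2\operatorname{Ric}(\partial_r,\partial_r)+\sigma^2(H^2-|\mathrm{II}|^2)+2\sigma\sigma'H .
\]
Here $H=\frac{q-1}{r}+O(1)$ and $H^2-|\mathrm{II}|^2=\frac{(q-1)(q-2)}{r^2}+O(r^{-1})$ refer to the level sets of $r$. Hence there is $r_0>0$ such that $\hat R\ge R_g$ wherever $r\le r_0$ and $0\le-\sigma'\le\sigma/4r$. We first make $\sigma$ positive by a $C^1$-small change near $r_0$, keeping $\hat R>1$. As $\int_0 dr/r$ diverges, we can then raise $\sigma$ to $1$ at any sufficiently small radius $\delta$ while respecting this inequality.
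\end{proof}

When $S$ is finite, the rescaled boundary metric is $C^2$-close to a round one, so it is equivariantly isotopic to it. When $S=\bS^p$ has trivial normal bundle, the boundary metric extends to a PSC metric on $D^{p+1}\times\bS^{q-1}$ that is a product near the boundary \cite{GL}.

\begin{lemma}\label{lem:glue}
Let the closed manifold $M$ be obtained by gluing blocks $X_i$ along their boundary components. Let $f\in H^2(M;\Lambda)$ satisfy $\sys_f(X_i)>A$ for all $i$. Then $(M,f)$ is $A$-large if either
\begin{enumerate}[(i)]
\item the gluing maps are isometries; or
\item for each interface $Y$, the two metrics on $Y$ are isotopic and $f$ vanishes on $H_2(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $A<A'<\min_i\sys_f(X_i)$ and insert a cylinder $Y\times[0,L]$ at each interface. Let $T$ be an integral $2$-cycle of mass at most $A'$. In each cylinder, some slice $T\cap(Y\times\{t\})$ has mass at most $A'/L$. For $L$ large, the isoperimetric inequality of Federer--Fleming \cite{FF} fills this slice in $Y$ by an integral chain of mass $O(L^{-2})$.

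Cutting along the slices and adding the fillings writes $T=\sum T_i$, where $T_i$ is a cycle in the union of $X_i$ with the adjacent parts of the cylinders. Collapsing these parts moves $T_i$ into $X_i$ with mass at most $A'+O(L^{-2})<\sys_f(X_i)$. Thus $\la f,T\rg=0$.

(ii) We may first shrink the metric on $Y$, then run a shrunken copy of the isotopy, and finally expand. This gives a path of metrics with $R>1$. Traversing it slowly makes $Y\times[0,1]$ a block with $\sys_f=\infty$, and (i) applies.
\end{proof}

If $f$ vanishes on $H_2(X_i)$, it suffices in (ii) that $X_i$ have a PSC metric that is a product near the boundary, since we may rescale it.

\begin{lemma}\label{lem:ops}
Let $(N,f)$ be $A$-large.
\begin{enumerate}[(i)]
\item If $N'$ is obtained by a surgery of codimension at least $3$, and $f'$ is the restriction of an extension of $f$ over the trace, then $(N',f')$ is $A$-large.
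\item For any closed $Y$ and $f'\in H^2(Y;\Lambda)$, the pair $(N\times Y,f+f')$ is $A$-large.
\end{enumerate}
Moreover, if $E\to Y$ is an $\mathbb{HP}^2$-bundle with isometric structure group, then $E$ is $A$-large for every class pulled back from $Y$.
\end{lemma}

\begin{proof}
In (i), Lemma \ref{lem:bend} gives $\sys_f(N^\circ)>A$. The class $f'$ vanishes on $D^{p+1}\times\bS^{q-1}$ because the handle is contractible, so Lemma \ref{lem:glue} applies. For the other claims, we dilate $Y$ (and shrink the fibers of $E$) and use that the projections are $1$-Lipschitz.
\end{proof}

Let $a_0,a_1,a_2$ be pairwise coprime. The weighted projective plane $\bP=\bP(a_0,a_1,a_2)$ is the quotient of $\bS^5$ by the circle acting with these weights. Let $\bP^\circ$ be the complement of small cone neighborhoods of the three coordinate points, so that $\partial\bP^\circ$ consists of three lens spaces. The preimage of $\bP^\circ$ in $\bS^5$ is $2$-connected. Hence $\bP^\circ$ is simply connected, and $H_2(\bP^\circ;\bZ)\cong\bZ$ is detected by the Euler class $x$ of the circle bundle. Also, $c_1(\bP^\circ)=(a_0+a_1+a_2)x$.

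\begin{proposition}\label{prop:wp}
Let $a=\min a_i$. Then $\bP^\circ$ has a torus-invariant block metric, with boundary isotopic to round lens spaces, for which $x$ is represented by the curvature form of an invariant connection with comass at most $(\pi a)^{-1}$. In particular, every homologically non-trivial integral $2$-cycle in $\bP^\circ$ has mass at least $\pi a$.
\end{proposition}

\begin{proof}
We smooth the Fubini--Study metric with cone angles $2\pi\beta_i$, where $\beta_i=a/a_i\le1$. Equip the $i$-th factor of $\bC^3$ with the metric $g_i=dr_i^2+h_i(r_i)^2d\phi_i^2$, where
\[
h_i(r)=\beta_ir+(1-\beta_i)\,\ve\tanh(r/\ve).
\]
The product metric is smooth with non-negative sectional curvature. Put $\mu_i=\int_0^{r_i}h_i$ and $\mu=\sum\mu_i/\beta_i$. Since $\nabla^2\mu_i=h_i'g_i$ and $h_i'\ge\beta_i$, we have $\nabla^2\mu\ge\sum g_i$ and $\mu\ge\frac12\sum r_i^2$.

On the sphere $Z=\{\mu=\frac12\}$, we have $|\nabla\mu|^2\le\sum(r_i+\ve/\beta_i)^2\le4$ for $\ve$ small. The principal curvatures of $Z$ are therefore at least $\frac12$. By the formulas of Gauss and O'Neill, $\bP=Z/\bS^1$ has sectional curvature at least $\frac14$, so $R\ge3$.

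The form $\theta=\frac2a\sum\mu_i\,d\phi_i$ takes the value $2\mu=1$ on the generator $\sum a_i\partial_{\phi_i}$ along $Z$, so it is a connection form. Its differential is $2/a$ times the K\"ahler form of the product metric. Thus $d\theta/2\pi$ has comass at most $(\pi a)^{-1}$. We conclude by Lemma \ref{lem:bend}, pulling back the connection by the $1$-Lipschitz map.
\end{proof}

\section{Systolic freedom in dimension four}\label{sec:four}

For coprime integers $p>q>0$, let $B_{p,q}$ be the Milnor fiber of the $\mathbb Q$-Gorenstein smoothing of the singularity $\frac1{p^2}(1,pq-1)$. It is a rational homology ball, and it is a free $\bZ_p$-quotient of the Milnor fiber of the $A_{p-1}$ singularity.

\begin{lemma}\label{lem:wahl}
The ball $B_{p,q}$ has a PSC metric that is a product near the boundary.
\end{lemma}

\begin{proof}
Consider the Ricci-flat Gibbons--Hawking metric
\[
g=V|dy|^2+V^{-1}\theta^2,\qquad V=\sum_{j=1}^p\frac1{2|y-y_j|},\qquad y\in\bR^3,
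\]
whose centers $y_j$ form a regular $p$-gon about the origin. The group $\bZ_p$ acts by isometries covering rotations of the polygon, and $B_{p,q}$ is the quotient of $\{|y|\le\rho\}$ for $\rho$ large; see \c Suvaina \cite{Suv}.

The function $u=(1+|y|^2)^{-1/4}$ is strictly superharmonic on $\bR^3$, and $\Delta_gu=V^{-1}\Delta_{\bR^3}u$. So $u^2g$ has scalar curvature $-6u^{-3}\Delta_gu$, which is positive except at the centers. We make it positive everywhere by adding to $u$ a small, invariant, compactly supported function with negative Laplacian at the centers.

At infinity, $g$ is asymptotic to a flat cone with radial coordinate $(2p|y|)^{1/2}$. Hence $u^2g$ converges in $C^2$ to a round cylinder, and a cutoff far along the end completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
By Lemma \ref{lem:ops}(i), it suffices to treat $\CP^2$ and $\bS^2\times\bS^2$.

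\step{Step 1: $\CP^2$.}
Let $p_0,p_1,p_2$ be a positive solution of the Markov equation $p_0^2+p_1^2+p_2^2=3p_0p_1p_2$. Its entries are pairwise coprime. By repeatedly replacing the smallest entry $p_0$ with $3p_1p_2-p_0$, we may assume that $\pi p_i^2>A$ and $p_i>1$ for all $i$.

The plane $\bP=\bP(p_0^2,p_1^2,p_2^2)$ has singularities $\frac1{p_i^2}(1,p_iq_i-1)$ and admits a $\mathbb Q$-Gorenstein smoothing to $\CP^2$ \cite{HP}. Therefore
\[
\CP^2\cong\bP^\circ\cup B_{p_0,q_0}\cup B_{p_1,q_1}\cup B_{p_2,q_2}.
\]
The generator $f$ of $H^2(\CP^2;\bZ)$ vanishes on the second homology of the rational balls and of the lens spaces. Proposition \ref{prop:wp} gives $\sys_f(\bP^\circ)>A$. Any two PSC metrics on a closed orientable three-manifold are isotopic, by Bamler--Kleiner \cite{BK}. Lemmas \ref{lem:wahl} and \ref{lem:glue}(ii) now show that $(\CP^2,f)$ is $A$-large.

\step{Step 2: $\bS^2\times\bS^2$.}
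Take the weights $(a_0,a_1,a_2)=(K-1,K,K+1)$ with $K$ even and $\pi(K-1)>A$. Then $\bP^\circ$ is spin. By Proposition \ref{prop:wp} and Lemma \ref{lem:glue}(i), the double $D(\bP^\circ)$ is $A$-large for every class. We show that two surgeries on circles turn it into $\bS^2\times\bS^2$.

The orbit space $\bP^\circ/T^2$ is a triangle with truncated corners. Over its $j$-th side a circle $n_j\subset T^2$ collapses, and $|\det(n_i,n_j)|=a_k$ for $\{i,j,k\}=\{0,1,2\}$. Remove collars of sides $1$ and $2$. The preimage of the remaining region is $\bS^1\times D^3$. The preimage of each collar is $I\times\bS^1\times D^2$, attached along $I\times\bS^1\times\partial D^2$, which amounts to a $2$-handle along $n_j$ followed by a $3$-handle. Thus $\bP^\circ$ is obtained by adding two $3$-handles to
\[
W=(\bS^1\times D^3)\cup(\text{two $2$-handles, along circles of degrees $a_2$ and $a_1$}).
\]

In the five-dimensional handlebody $W\times I$, the attaching circles are determined up to isotopy by their degrees. Handle slides carry out the Euclidean algorithm and reduce the degrees to $1$ and $0$. After cancelling the $1$-handle, $W\times I$ is a $D^3$-bundle over $\bS^2$. It is spin, so $D(W)=\partial(W\times I)\cong\bS^2\times\bS^2$.

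The region between $D(W)$ and $D(\bP^\circ)$ in $\bP^\circ\times I$ is a cobordism with two $3$-handles. Their attaching spheres lie in $\partial W$, a connected sum of three lens spaces, so they are null-homologous. Hence the tautological class of $D(W)$ extends over the cobordism. Read backwards, the cobordism is the trace of two surgeries on circles in $D(\bP^\circ)$. These have codimension $3$, and Lemma \ref{lem:ops}(i) finishes the proof.
\end{proof}

\begin{remark}
The stable systole of these metrics stays bounded, as it must by \cite{Str,CHZ}. In Step 1, every representative of the class of a line crosses the long necks, but a large multiple of this class has a representative in $\bP^\circ$.
\end{remark}

\section{Systolic freedom in higher dimensions}\label{sec:high}

\subsection{The index polynomial}
Fix $A>0$, a lattice $\Lambda$, and an element $\xi\in\Lambda^*$ that is zero or primitive. Let $E_d$ be the bordism group of closed manifolds $N^d$ with a map $f:N\to K(\Lambda,2)$ and a spin structure on $TN\oplus f^*L_\xi$, where $c_1(L_\xi)=\xi$. We identify $f$ with its class in $H^2(N;\Lambda)$. The group $E_d$ is finitely generated. Let $\cL_d\subset E_d$ be the subgroup of classes with an $A$-large representative.

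The \textbf{index polynomial} of $(N,f)$ is
\[
I_N(t)=\int_N\hat A(TN)\,e^{\la t,f\rg},\qquad t\in\Lambda^*\otimes\bR .
\]
It vanishes if $d$ is odd. For $d=2m$, the index theorem places it in the group $\cP_m$ of polynomials $Q$ of degree at most $m$ that satisfy $Q(-t)=(-1)^mQ(t)$ and are integer-valued on $\frac\xi2+\Lambda^*$. Index polynomials multiply under products. By Lemma \ref{lem:ops}(ii), $I(\cL_*)$ is an ideal in the graded ring $I(E_*)$.

\begin{lemma}\label{lem:kernel}
Let $z\in E_d$ have $I_z=0$. If $\xi=0$, assume also that its $\alpha$-invariant vanishes. Then $z\in\cL_d$.
\end{lemma}

\begin{proof}
We have $E_d=\tilde\Omega^{\rm spin}_{d+2}(\mathrm{Th})$, where $\mathrm{Th}$ is the Thom space of $L_\xi$. Let $D:E_d\to\widetilde{ko}_{d+2}(\mathrm{Th})$ be the natural map. We first show that $Dz=0$.

If $\xi$ is primitive, then $\mathrm{Th}\simeq\CP^\infty\wedge K(\Lambda',2)_+$ with $\Lambda'=\ker\xi$. If $\xi=0$, then $\mathrm{Th}$ splits stably into a sphere, which carries the $\alpha$-invariant, and double suspensions of spaces of this form. Each quotient $\CP^{2j}/\CP^{2j-2}$ is an even suspension of $\CP^2$, and $ko\wedge\CP^2\simeq\Sigma^2ku$ by Wood's theorem. Since $K(\Lambda',2)$ has only even cells, the reduced $ko$-homology of $\CP^\infty\wedge K(\Lambda',2)_+$ is torsion-free and concentrated in even degrees. Rationally, $Dz$ is the class $f_*(\hat A\frown[N])$, which is recorded by $I_z$. Hence $Dz=0$.

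It remains to see that $\ker D\subset\cL_d$, and we may check this after localizing at $2$ and after inverting $2$. Stolz \cite{St94} proved that for any space $X$, the $2$-local kernel of $\Omega_*^{\rm spin}(X)\to ko_*(X)$ is generated by $\mathbb{HP}^2$-bundles with isometric structure group whose map to $X$ factors through the base. These give classes in $\cL_d$ by Lemma \ref{lem:ops}.

After inverting $2$, both Atiyah--Hirzebruch spectral sequences are concentrated in even degrees. So $E_*$ is free over $\Omega^{\rm spin}_*$, on a basis that $D$ maps to a basis over $ko_*$. Thus $\ker D=(\ker\alpha)\cdot E_*$. The classes in $\ker\alpha$ have PSC representatives \cite{St92}, and Lemma \ref{lem:ops}(ii) applies.
\end{proof}

Let $P_k(y)=\binom{y+(k-1)/2}{k}$, and let $h$ be the hyperplane class. For $u\in\Lambda$ with $\xi(u)\equiv k+1\pmod2$, the pair $(\CP^k,hu)$ defines a class in $E_{2k}$ with index polynomial $P_k(\la t,u\rg)$.

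\begin{lemma}\label{lem:gen}
If $\xi$ is primitive, these polynomials generate the graded ring $\bigoplus_m\cP_m$.
\end{lemma}

\begin{proof}
Choose coordinates in which $\frac\xi2+\Lambda^*$ is given by $t_1\in\frac12+\bZ$ and $t_2,\dots,t_r\in\bZ$. Suppose that $r>1$, and put $\epsilon_k=1$ for $k$ even and $\epsilon_k=0$ for $k$ odd. Every $Q\in\cP_m$ can be written uniquely as
\[
Q=\sum_kP_k(t_r+\epsilon_kt_1)\,Q_k(t_1,\dots,t_{r-1}).
\]
For fixed $t_1\in\frac12+\bZ$, the first factors form a basis of the integer-valued polynomials in $t_r$. Therefore $Q_k\in\cP_{m-k}$, and we are reduced to $r=1$.

In this case, the coefficient $c$ of $t^m/m!$ in $Q$ is an integer. If $m$ is odd then $c$ is even, because the $(m-1)$-st central difference of $Q$ is $ct$ and is integral at $t=\frac12$. For $m$ even, $P_m(t)$ has $c=1$. For $m$ odd, $P_1(2t)P_{m-1}(t)$ and $P_m(2t)$ have $c=2m$ and $c=2^m$, whose greatest common divisor is $2$. Subtracting a combination of these leaves an element of $\cP_{m-2}$. We conclude by induction, using
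\begin{equation}\label{eq:one}
1=P_2(3t)-9P_2(t)\in\cP_2. \qedhere
\end{equation}
\end{proof}

\subsection{Approximation by orbifolds}

\begin{lemma}\label{lem:toric}
Let $\xi=0$. Let $X=\bP(L\oplus\bC)\to Y$ be a $\CP^1$-bundle over a product of complex projective spaces, with $X$ spin and $m=\dim_\bC X\ge2$. Then $I_X\in I(\cL_{2m})$ for every $f\in H^2(X;\Lambda)$.
\end{lemma}

\begin{proof}
Write $X=Z/T^b$, where $Z\subset\bC^{m+b}$ is a product of $b$ odd-dimensional round spheres and $T^b$ acts through an integer weight matrix $W$ of size $b\times(m+b)$. Call a set $V$ of columns a \emph{vertex} if it contains exactly one coordinate from each sphere. The corresponding minors satisfy $\det W_V=\pm1$. The classes $x_1,\dots,x_b$ of the torus bundle form a basis of $H^2(X;\bZ)$. So $f=\sum x_ju_j$ with $u_j\in\Lambda$, and the columns of $W$ have even sum.

\step{Step 1: Choice of weights.}
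Fix a narrow closed convex cone of real matrices containing $W$ in its interior, on which the vertex minors vanish only at the origin. We choose an integer matrix $W_1$ in this cone and set $W'=W+sW_1$, with $s=\ell!$ and $\ell$ large.

Distinct vertex minors are non-proportional irreducible polynomials in the matrix entries, so the common zero set of two of them has codimension two. It does not contain $W$. For generic $W_1$, the polynomials $s\mapsto\det W'_V$ therefore have no common complex root in pairs. The greatest common divisor of two of their values then divides a fixed non-zero integer, and hence divides $s$. Since $\det W'_V\equiv\pm1\pmod s$, these values are pairwise coprime.

Let $X'$ be the quotient of $Z$ by the action with weights $W'$. The support of a point of $Z$ either is a vertex or contains two vertices, and in the second case the isotropy is trivial. So $X'$ is an orbifold with isolated singular points, of orders $|\det W'_V|$.

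\step{Step 2: A large manifold.}
A tangent subspace of $Z$ on which all sectional curvatures vanish projects to each sphere with rank at most one. It thus has dimension at most $b<2m$. By compactness and O'Neill's formula, after a fixed rescaling of $Z$ all the quotients $X'$ have $R>1$.

The metric connection of $Z\to X'$ depends smoothly on $W'$ in the cone and is homogeneous of degree $-1$. So the classes $x_j$ of $X'$ have representatives of comass $O(1/s)$. Let $X'^\circ$ be the block given by Lemma \ref{lem:bend}. For $s$ large, every integral cycle in $X'^\circ$ on which some $x_j$ is non-zero has mass greater than $A+1$.

As $W'\equiv W\pmod2$, the block $X'^\circ$ and its double $N$ are spin. Let $\Pi=\prod_V|\det W'_V|$. The class $\Pi\sum x_ju_j$ vanishes on $\partial X'^\circ$, so it extends by zero over the second half of $N$. With this class, $N$ is $A$-large by Lemma \ref{lem:glue}(i).

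\step{Step 3: The limit.}
A double has vanishing $\hat A$-genus, so
\[
I_N(t)=\int_{X'}\hat A(TX')\bigl(e^{\Pi\sum_jx_j\la t,u_j\rg}-1\bigr).
\]
Stably, $TX'$ is the sum of the line bundles given by the columns $w_i'$ of $W'$. For a homogeneous polynomial $\varphi$ of degree $m$ and generic integers $\lambda_i$, the localization formula reads
\[
\int_{X'}\varphi(x)=\sum_V\frac{\pm\varphi(x_V)}{\det W'_V\prod_{i\notin V}(w_i'\cdot x_V+\lambda_i)},\qquad\text{where }\ w_i'\cdot x_V+\lambda_i=0\ \text{ for } i\in V.
\]
The signs are constant on the cone, and $\Pi$ is a polynomial in $s$ equal to $1$ at $s=0$. The coefficients of $I_N$ are therefore given by elements of $\mathbb Q(s)$ that are regular at $s=0$. Their values at $s=0$ are the coefficients of $I_X-\hat A(X)$. This equals $I_X$, since $X$ is spin and PSC.

For every prime $p$, we have $\ell!\to0$ in $\mathbb Q_p$. Hence the image of $I_X$ in $\cP_m/I(\cL_{2m})$ is divisible by every prime power. This group is finitely generated, so the image is zero.
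\end{proof}

Doubles have no non-zero Stiefel--Whitney numbers, so the non-spin case needs one more example.

\begin{lemma}\label{lem:odd}
For every even $k\ge4$, there is an $A$-large pair $(N^{2k},c)$ with $c\in H^2(N;\bZ)$, $c\equiv w_2(N)\pmod2$, and $\int_Nc^k$ odd.
\end{lemma}

\begin{proof}
Take the weights $(a_0,a_1,a_2)=(K-2,K,K+2)$ with $K\equiv1\pmod4$ large, and set $\Pi=a_0a_1a_2$. The singularities of $\bP$ are $\frac1K(1,-1)$ and $\frac1\nu(1,2)$ for $\nu=K\pm2$. The minimal resolution of the first is a chain of $(-2)$-curves. That of the others is a chain with self-intersections $-\frac{\nu+1}2$ and $-2$, both even. So the minimal resolution of $\bP$ is $F=\bP^\circ\cup C_0\cup C_1\cup C_2$ with each $C_i$ spin.

The toric surface $F$ is obtained from $\bP$ by successively inserting a ray $n$ between adjacent rays $n',n''$ of the fan. Each insertion is an equivariant connected sum, at the fixed point of the cone $(n',n'')$, with the orientation-reversed toric orbifold with rays $n',n'',-n$. The latter is a quotient of $\bS^5$ by a subgroup of $T^3$, so it has positive curvature. Lemma \ref{lem:bend} and the proof of Lemma \ref{lem:glue}(ii) thus extend the metric of Proposition \ref{prop:wp} to an invariant metric on $F$ with $R>1$.

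Let $\bS^1$ act on $\bP$, and hence on $F$, by rotating the first coordinate. Set
\[
N=(F\times\bS^{2k-3})/\bS^1\longrightarrow\CP^{k-2},
\]
and let $N^\circ$ and $N_i$ be the subbundles with fibers $\bP^\circ$ and $C_i$. The manifold $N$ resolves the orbifold $(\bS^5\times\bS^{2k-3})/T^2$. The torus bundle over this orbifold has two classes: an extension $x$ of the fiber class, and the hyperplane class $y$ of the base. The class $\Pi x$ descends to the underlying space. Let $c$ be its pullback to $N$, which restricts to a multiple of $y$ on each $N_i$. From $(a_0x+y)x^2=0$ and $\int x^2y^{k-2}=1/\Pi$ we get
\[
\int_Nc^k=\Pi^{k-1}/a_0^{k-2},
\]
which is odd.

On $F$, the class $w_2(N)-c$ vanishes modulo $2$ on $\bP^\circ$ and on each $C_i$. It therefore vanishes on $F$, since the lens spaces have odd order. So it equals $0$ or $y$ on $N$. On $N^\circ$ we have $y\not\equiv0$ and $c_1=3Kx+ky\equiv c$, whence $w_2(N)\equiv c$.

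Finally, give $N$ a connection metric and dilate the base. For a large dilation, $N^\circ$ and the $N_i$ are blocks, $x$ has a representative of comass at most $2/\pi(K-2)$ on $N^\circ$, and $y$ has a representative of arbitrarily small comass. All four blocks then have $\sys_c>A$, and Lemma \ref{lem:glue}(i) applies.
\end{proof}

\begin{proposition}\label{prop:onto}
Let $m\ge2$ and $Q\in\cP_m$. If $\xi=0$, assume that $Q(0)=0$. Then $Q\in I(\cL_{2m})$.
\end{proposition}

\begin{proof}
\step{The case $\xi=0$.}
We induct on the rank of $\Lambda$, the case of rank zero being trivial. Choose a basis $e_j$ of $\Lambda$, and let $\delta Q=Q(t_1+\frac12,t_2,\dots)-Q(t_1-\frac12,t_2,\dots)$. Then $\delta Q$ belongs to the group $\cP_{m-1}$ for the twist $e_1^*$. By Lemma \ref{lem:gen}, it is an integer combination of polynomials $I_Y$, where $(Y,\sum f_je_j)$ is a product of projective spaces with $f_1\equiv w_2(Y)$.

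For each such $Y$, let $c_1(L)=f_1$, so that $X=\bP(L\oplus\bC)$ is spin. Let $y\in H^2(X;\bZ)$ be dual to the section with normal bundle $L$, and give $X$ the class $ye_1+\sum_{j>1}f_je_j$. Then $\delta I_X=I_Y$, by multiplicativity of $\hat A$ along this section. Subtracting these $I_X$ from $Q$ leaves a polynomial that is independent of $t_1$ and vanishes at $0$. We conclude by Lemma \ref{lem:toric} and induction.

\step{The case $\xi\ne0$.}
By Lemma \ref{lem:gen} and the ideal property, it suffices to treat a product of two generators with $k=1$, and a single generator $P_k(\la t,u\rg)$ with $k\ge2$. Theorem \ref{thm:main}(a) handles the first case and $k=2$. For $k$ odd, $\xi(u)$ is even, so we may push forward the rank-one spin case along $u$.

For $k\ge4$ even, we may likewise assume that $\Lambda=\bZ$ and $\xi=u=1$. By \eqref{eq:one}, $I(\cL_{2k})$ contains $\cP_{k-2}$. So we only need an element of $I(\cL_{2k})$ in which $t^k/k!$ has coefficient $1$. Lemma \ref{lem:odd} gives an odd coefficient. The spin case applies to $P_k(t+\frac12)+P_k(t-\frac12)$, and doubling the class $f$ then gives the coefficient $2^{k+1}$. An integer combination has coefficient $1$.
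\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $d=\dim M$ and $\Lambda=H_2(M;\bZ)/\mathrm{tors}$, and let $f$ be the tautological class. We use the following form of the Gromov--Lawson bordism argument \cite{GL,EF}. If $N$ and $M$ are bordant over a tangential structure $B$, with $d\ge5$ and $M\to B$ $2$-connected, then $M$ is obtained from $N$ by surgeries of codimension at least $3$ within a $B$-bordism. Our structures $B$ include a map to $K(\Lambda,2)$. By Lemma \ref{lem:ops}(i), it is thus enough to find an $A$-large manifold in the bordism class of $M$.

Suppose first that $M$ is spin$^c$. Choose $\xi$ with $\xi(f)\equiv w_2(M)$. The structure defining $E_d$ is simply connected with $\pi_2=\Lambda$, so the structure map of $M$ is $2$-connected. If $\xi=0$, then $M$ and all classes in $\cL_d$ have vanishing $\alpha$-invariant, since they have PSC representatives. Proposition \ref{prop:onto} gives $z\in\cL_d$ with $I_z=I_M$, where we take $z=0$ if $d$ is odd. By Lemma \ref{lem:kernel}, $[M]-z\in\cL_d$.

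If $M$ is not spin$^c$, then $w_2(M)$ is non-zero on the torsion of $H_2(M;\bZ)$. So $M\to BSO\times K(\Lambda,2)$ is $2$-connected. The group $\Omega^{SO}_d(K(\Lambda,2))$ is generated by products $Y\times\prod\CP^{k_i}$ on which $f$ is pulled back from the projective spaces. If $\dim Y>0$, we may take $Y$ to be PSC \cite{GL}. Otherwise, the product has a factor $\bS^2\times\bS^2$ or $\CP^k$ with $k\ge2$, which is $A$-large by the cases already proved. In both situations Lemma \ref{lem:ops}(ii) applies.
\end{proof}

\section{The stable systole}\label{sec:stable}

Let $\Theta$ be the graph with two vertices joined by three edges, two of them oriented one way and the third the other way. All graphs below cover $\Theta$, and $\bT$ is its universal cover. For an edge $e$ at a vertex $v$, let $\epsilon_{ve}=1$ if $e$ leaves $v$ and $\epsilon_{ve}=-1$ otherwise. A \textbf{flow} is a function $\alpha$ on edges with $\sum_e\epsilon_{ve}\alpha_e=0$ at each vertex. An example is the flow $a^0$ with values $(1,1,2)$ on $\Theta$. We identify flows with their lifts.

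A real function $w_{v,e}$ on incident pairs is \textbf{$\alpha$-balanced} if
\[
w_{v,e}\equiv w_{v',e}\pmod\bZ\ \text{ for each edge } e=vv',\qquad \sum_e\epsilon_{ve}\alpha_ew_{v,e}=0\ \text{ for each } v.
\]
We write $\osc_vw=\max_ew_{v,e}-\min_ew_{v,e}$ and $\|w\|=\sum_v\osc_vw$.

\begin{lemma}\label{lem:flow}
For every integer $\lambda\ge1$, there are a finite cover $G$ of $\Theta$ and a non-empty open set $U$ of flows on $G$, with values in $(1,5)$, with the following property. If $\alpha\in U$ and $w$ is a finitely supported $\alpha$-balanced function on $\bT$ with $\|w\|\le\lambda$, then $\|w\|=0$.
\end{lemma}

\begin{proof}
Call a finitely supported integer $1$-cochain $n$ on $\bT$ \emph{trivial} if it is the coboundary of a finitely supported function. Write $\la n,\alpha\rg=\sum n_e\alpha_e$.

\step{Step 1: Choice of the flows.}
A non-trivial cochain $n$ pairs non-trivially with a flow on some finite cover. Indeed, take a ball in $\bT$ containing the support of $n$ in its interior. Then $n$ has non-zero sum along a path between two leaves of the ball. Join these leaves by a new path so that the resulting graph immerses in $\Theta$. By M.~Hall's theorem \cite{Sta}, this graph embeds in a finite cover, and its cycle is the required flow.

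We now choose integers $1=d_0<d_1<\cdots$ and numbers $\delta_i>0$ inductively, starting from the flow $2a^0$. Given $d_i$, let $\mathcal N_i$ be the set of non-trivial cochains with $\sum|n_e|\le10\lambda$ whose support has diameter at most $5\lambda d_i+2$. It is finite modulo deck transformations. Pass to a finite normal cover on which every element of $\mathcal N_i$ pairs non-trivially with some flow. A small generic perturbation $\alpha$ of the current flow on this cover satisfies
\begin{equation}\label{eq:gap}
\inf_{n\in\mathcal N_i}|\la n,\alpha\rg|>\delta_i
\end{equation}
for some $\delta_i>0$. It also preserves the earlier inequalities, which are open in the supremum norm. Choose $d_{i+1}>\max\{d_i,10\lambda/\delta_i\}$. We stop at $i=5\lambda$, and let $U$ be a small neighborhood of the last flow.

\step{Step 2: Splitting $w$.}
Let $\phi_e\in[-\frac12,\frac12]$ represent $w_{v,e}$ modulo $\bZ$. For any set of $k$ edges of $\bT$, at least $k/2$ vertices meet both the set and its complement. Applying this to the superlevel sets of $|\phi|$ gives
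\[
\sum_e|\phi_e|\le2\sum_v\osc_v|\phi|\le2\lambda .
\]
The integers $n_{v,e}=w_{v,e}-\phi_e$ then satisfy $\sum_v\osc_vn\le5\lambda$. Adding an integer to $w$ at each vertex, which changes neither the hypotheses nor $\|w\|$, we may assume that $\min_en_{v,e}=0$. Then $\sum n_{v,e}\le10\lambda$, and the set $S$ of vertices where $n\ne0$ has at most $5\lambda$ elements.

\step{Step 3: Clustering.}
For each $i$, partition $S$ by the equivalence relation generated by being at distance at most $d_i$. For some $i<5\lambda$, the partitions for $d_i$ and $d_{i+1}$ agree. Their classes have diameter at most $5\lambda d_i$ and are more than $d_{i+1}$ apart.

For a class $C$, put $n^C_e=\sum_{v\in C}\epsilon_{ve}n_{v,e}$. Let $0\le j<d_{i+1}$, and sum the balancing condition over the $j$-neighborhood of $C$. This bounds $|\la n^C,\alpha\rg|$ by $5\sum|\phi_e|$, summed over the edges leaving that neighborhood. These sets of edges are disjoint for different $j$, so
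\[
|\la n^C,\alpha\rg|\le10\lambda/d_{i+1}<\delta_i .
\]
By \eqref{eq:gap}, every $n^C$ is trivial.

Hence there is a finitely supported function $\nu$ on vertices such that $\psi_e=w_{v,e}-\nu_v$ does not depend on the endpoint $v$ of $e$. Then $\alpha\psi$ is a finitely supported flow on a tree, so it vanishes. Thus $w_{v,e}=\nu_v$ and $\|w\|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Taking products with large round $2$-spheres reduces the claim to $n=2$. Fix $\lambda$, and let $G$ and $U$ be as in Lemma \ref{lem:flow}. Below, $C$ denotes universal constants.

\step{Step 1: The manifold.}
Choose an integer flow $a^1$ on $G$, proportional to an element of $U$, such that $a^0_ea^1_{e'}-a^0_{e'}a^1_e\ne0$ for all adjacent edges $e\ne e'$. Let $a=a^0+sa^1$, where $s$ is large and divisible by all these determinants. Then $a/K\in U$ for some $K>0$. A common divisor of adjacent values $a_e,a_{e'}$ divides their determinant, hence $s$, hence $a^0_e$ and $a^0_{e'}$. So adjacent values are coprime. Replace $G$ by a connected finite cover of girth greater than $25K^2\lambda$.

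Let $Y_0$ be $\bS^3$ minus three balls, with a fixed metric that has $R>2$ and identical round product collars. For $\eta\in\bR^3$ with sum zero, fix a closed $2$-form $\Phi_\eta$ on $Y_0$ that depends linearly on $\eta$, has outward fluxes $\eta_e$, and is a constant multiple of the area form on each collar. Glue copies of $Y_0$ along $G$ to get a closed manifold $Y$. The forms with fluxes $\epsilon_{ve}a_e$ fit together to a closed form $\Phi$ with integral periods and $|\Phi|\le CK$.

Let $M\to Y$ be a circle bundle with connection form $\theta$, of integral $1$ on the fibers, such that $d\theta=\Phi$. For a small universal $\kappa>0$, the metric $g_Y+\kappa^2K^{-2}\theta^2$ has $R>1$. The manifold $M$ is a union of pieces $M_v$, glued along lens spaces $L_e$ whose first homology is generated by the fiber.

\step{Step 2: The stable norm.}
Let $\chi_e$ be a fixed cutoff function on the collar of $M_v$ at $L_e$, equal to $1$ near $L_e$. The closed form
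\[
\omega_{v,\eta}=\Phi_\eta-\sum_e\frac{\eta_e}{\epsilon_{ve}a_e}\,d(\chi_e\theta)
\]
is supported in the interior of $M_v$. Its comass is at most $C|\eta|$, since $a_e>K$ and $|\theta|=K/\kappa$. By the Mayer--Vietoris and Gysin sequences, these forms span $H^2(M;\bR)$, and $b_2(M)$ is the number of vertices of $G$.

Represent $z\in H_2(M;\bZ)$ by a cycle whose part $T_v$ in $M_v$ has boundary $\sum_e\epsilon_{ve}\rho_eF_e$, where $F_e\subset L_e$ is a fiber and $\rho_e\in\bZ$. The projection of $T_v$ to $Y_0$ is a cycle, homologous to a combination of the boundary spheres with integer coefficients $m_{v,e}$. Put $w_{v,e}=m_{v,e}-\rho_e/a_e$. Stokes' theorem gives
\[
\int_z\omega_{v,\eta}=\sum_e\eta_ew_{v,e},\qquad \sum_e\epsilon_{ve}a_em_{v,e}=\int_{T_v}d\theta=\sum_e\epsilon_{ve}\rho_e .
\]
Thus $w$ is $a$-balanced, and $\|w\|>0$ unless $z$ is torsion. At each vertex, choose a permutation $\eta$ of $(1,-1,0)$ that realizes $\osc_vw$. Summing the resulting forms, whose supports are disjoint, gives $\|w\|\le C\|z\|_{\rm st}$.

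Suppose that $0<\|w\|\le\lambda$. Since $a_ew_{v,e}\in\bZ$, each non-zero oscillation is at least $(5K)^{-2}$. By the girth bound, the vertices with non-zero oscillation span a forest. At any other vertex $w$ is constant, and hence an integer by coprimality. Lift one component of the forest to $\bT$ and extend $w$ by zero. The result contradicts Lemma \ref{lem:flow}. Therefore $\stsys_2(M)\ge\lambda/C$.

\step{Step 3: Killing $\pi_1$.}
Each $M_v$ is simply connected, by coprimality, so $\pi_1(M)=\pi_1(G)$ is free. Also, $M$ is parallelizable. Spin surgeries on circles representing free generators give a simply connected spin manifold $M'$. As the circles form a basis of $H_1(M;\bZ)$, their complement $M^\circ$ has $H_2(M)\cong H_2(M^\circ)\cong H_2(M')$.

Give $M'$ the metric of Lemma \ref{lem:ops}(i), with necks of length $L$. Each of the finitely many sums of forms used in Step 2 pulls back to the block $M^\circ$ with no larger comass. On each boundary component $\bS^1\times\bS^2$ it is exact, say $d\beta$. We extend it over the neck as $d(\chi\beta)$, where $\chi$ decreases from $1$ to $0$ with $|\chi'|\le2/L$, and then by zero. For $L$ large, this gives $\stsys_2(M')\ge\lambda/2C$. Finally, $b_2(M')>0$, so $M'$ is $2$-essential by Poincar\'e duality.
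\end{proof}

\section{Systolic inequalities from birational geometry}\label{sec:kahler}

We use three known results.
\begin{enumerate}[(1)]
\item (Ou \cite{Ou}.) A compact K\"ahler manifold is uniruled if and only if its canonical class is not pseudo-effective.
\item (Cao--H\"oring \cite[Theorem 5.2]{CH}.) Let $Y\to Z$ be a fibration of compact K\"ahler manifolds whose general fiber $F$ is simply connected with $h^{2,0}(F)=0$. If $\beta$ is a K\"ahler class on $Y$ and $K_F+\beta|_F$ is pseudo-effective, then so is $K_{Y/Z}+\beta$.
\item (Jovinelly--Lehmann--Riedl \cite{JLR}.) Let $F$ be a projective $r$-fold, $H$ an ample real divisor class, and $\Gamma$ an irreducible curve with $K_F\cdot\Gamma<0$. Through each point of $\Gamma$ passes a rational curve $C$ with $H\cdot C\le(r+1)\,H\cdot\Gamma/(-K_F\cdot\Gamma)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Let $\alpha=[\omega]$. As in \cite{Tsi}, put $s=c_1(X)\cdot\alpha^{n-1}/\alpha^n$, so that $\bar R(\omega)=4\pi ns$. For $t<s$, the class $K_X+t\alpha$ pairs negatively with $\alpha^{n-1}$, so it is not pseudo-effective. In particular, $r\ge1$ by (1).

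Resolve the MRC fibration by a modification $\mu:Y\to X$ and a fibration $Y\to Z$ of compact K\"ahler manifolds, with $\mu$ an isomorphism near the general fiber. The base is not uniruled, so $K_Z$ is pseudo-effective. The general fiber is rationally connected, hence projective and simply connected with $h^{2,0}=0$.

\step{Step 1.}
Let $0<t<s$, and suppose that $K_F+t\alpha|_F$ is pseudo-effective on the general fiber. Apply (2) to $t\mu^*\alpha$ plus a small K\"ahler class, pass to the limit, and add the pullback of $K_Z$. Then $K_Y+t\mu^*\alpha$ is pseudo-effective, and so is its pushforward $K_X+t\alpha$. This is a contradiction. Hence there is a smooth rationally connected fiber $F\subset X$, with trivial normal bundle, on which $K_F+t\alpha|_F$ is not pseudo-effective.

\step{Step 2.}
By \cite[Theorem 0.2]{BDPP}, $F$ has a covering family of curves $\Gamma$ with $(K_F+t\alpha)\cdot\Gamma<0$. By (3), a very general point of $F$ lies on a rational curve $C$ with $\alpha\cdot C\le(r+1)/t$. Such a curve is free in $F$ \cite[II.3.11]{Kol}, hence in $X$, so its deformations sweep out an open subset of $X$.

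The components of the cycle space of a compact K\"ahler manifold are compact. The deformations of $C$ and their limits, which have rational components, therefore cover $X$. This gives $\uni(X,\omega)\le(r+1)/t$, and letting $t\uparrow s$ proves the inequality.

\step{Step 3.}
Suppose that $\uni(X,\omega)=(n+1)/s$. Then $r=n$, and Step 2 shows that $K_X+t\alpha$ is pseudo-effective for all $t>s$. So $K_X+s\alpha$ is pseudo-effective and has degree zero against $\alpha^{n-1}$, which forces $-K_X=s\alpha$. Every free rational curve has area at least $\uni(X,\omega)$, and hence satisfies $-K_X\cdot C\ge n+1$. By Cho--Miyaoka--Shepherd-Barron \cite{CMSB}, this characterizes $\CP^n$ among uniruled projective manifolds. Conversely, lines realize equality for every K\"ahler metric on $\CP^n$.
\end{proof}

\end{document}
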